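# Gradient estimates for the ∞-Laplacian: free of the dimension, uniform in p, and sharp in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an interior $C^{1,\alpha}$ estimate for $\Delta_\infty u=f\in L^\infty$ in which neither the exponent nor the constant depends on the dimension. It applies to the variable-exponent ∞-Laplacian of Lindqvist and Lukkari. We also prove, in every dimension, a $C^{1,\alpha}$ estimate for $p$-harmonic functions that is uniform as $p\to\infty$. In the plane we obtain the estimate with the optimal exponent and an absolute constant for all $2\le p\le\infty$. For $p=\infty$ this is the endpoint $C^{1,1/3}$ estimate.

## 1. Introduction

Write $A[\xi]=\xi\cdot A\xi$ and $\Delta_\infty u=D^2u[Du]$. Equations are understood in the viscosity sense. Lindqvist and Lukkari [LL] proved existence and uniqueness of Lipschitz solutions of
$$\Delta_\infty u+|Du|^2\ln|Du|\;Du\cdot D\ln p(x)=0,\tag{1.1}$$
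extending Jensen's theorem [J] for $\Delta_\infty u=0$. Both equations arise as limits of $p$-Laplace equations. We study the regularity of the gradient and its behaviour in this limit.

### Previous results

For ∞-harmonic functions in the plane, Savin [S1] proved $C^1$ regularity, and Evans and Savin [ES] proved a $C^{1,\alpha}$ estimate. Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ [A] shows that $\alpha\le1/3$.

Xu [X] recently proved planar $C^{1,1/3}_{\rm loc}$ regularity and $C^1$ convergence of the $p$-harmonic approximations. He asked whether a $C^{1,1/3}$ *estimate* holds, and whether it holds uniformly for $2\le p\le\infty$ [X, Remark 1.5(i), (iii)]. For finite $p$, the optimal planar exponent is due to Iwaniec and Manfredi [IM]. Sobral, Teixeira and Urbano [STU] obtained estimates, for each fixed $p\in(2,\infty]$, with every exponent strictly below the optimal one.

In higher dimensions, Evans and Smart [ESm] proved everywhere differentiability. Lindgren [L] extended this to $C^1$ right-hand sides. A preprint of OpenAI [O] proves a $C^{1,\alpha_n}$ estimate for $\Delta_\infty u=0$ in $\mathbb R^n$, with exponent and constant depending on $n$. I know of no earlier $C^1$ theorem for (1.1) or for general bounded right-hand sides.

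### New results

Let $\|\cdot\|_{C^\alpha}$ denote the supremum norm plus the Hölder seminorm.

**Theorem 1.** *There are absolute constants $\alpha>0$ and $C$ with the following property. For every $n$, if $u\in C(B_1)$ satisfies $-M\le\Delta_\infty u\le M$ in $B_1\subset\mathbb R^n$, then*
$$\|Du\|_{C^\alpha(B_{1/2})}\le C\big(\operatorname{osc}_{B_1}u+M^{1/3}\big).$$

**Corollary 2.** *Let $p(\cdot)$ be positive and $C^1$. In every dimension, every continuous solution of (1.1) is in $C^{1,\alpha}_{\rm loc}$, with the absolute exponent $\alpha$ of Theorem 1.*

**Theorem 3.** *For every $n$ there are $\alpha(n)>0$ and $C(n)$ such that, for all $p\in[2,\infty)$, every $p$-harmonic function in $B_1\subset\mathbb R^n$ satisfies*
$$\|Du\|_{C^{\alpha(n)}(B_{1/2})}\le C(n)\operatorname{osc}_{B_1}u.$$
*In particular, if $p$-harmonic functions converge locally uniformly as $p\to\infty$, so do their gradients.*

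**Theorem 4.** *Let $n=2$ and*
$$\alpha_p=\frac{p+\sqrt{p^2+12(p-1)}}{6(p-1)},\qquad\alpha_\infty=\frac13 .$$
*There is an absolute constant $C$ such that, for all $p\in[2,\infty]$, every $p$-harmonic function in $B_1$ satisfies*
$$\|Du\|_{C^{\alpha_p}(B_{1/2})}\le C\operatorname{osc}_{B_1}u.$$

The exponent $\alpha_p\geq 1/3$ is optimal for every $p>2$, by [IM] and [A]. Theorem 4 answers both questions of Xu and reaches the endpoints left open in [STU]. Its proof does not use [X] or [IM].

The exponents in Theorems 1 and 3 are not explicit. I do not settle whether $1/3$ is the optimal exponent for $n\ge3$.

### Methods and credit

Theorems 1 and 3 rest on a Liouville theorem in Hilbert space. The anisotropic blow-up is from [ES]. The overall strategy is that of [O]: take an extremal Jensen defect, form its variance-penalized envelope, and propagate contact to small times.

Here that strategy is carried out without local compactness and without viscosity theory in the limit space. We use only the convexity criterion of [ACJS]. The random-walk step of [O] is replaced by a convexity inequality, which combines an idea of Armstrong and Smart [AS] with a projective change of variables.

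Theorem 4 uses a different observation. If $G$ solves the hodograph equation, then $x\mapsto x-DG(Du(x))$ is quasiregular, so it is injective when it is close to the identity. Hodograph methods for these equations appear in [IM] and [B].

We use the theorem of sums and stability of viscosity solutions [CIL], and the following standard facts.

* **(F1)** $p$-harmonic functions satisfy the comparison principle and are viscosity solutions of $|Du|^2\Delta u+(p-2)\Delta_\infty u=0$ [JLM]. For $2\le p\le p_0$, the estimate of Theorem 3 holds with exponent and constant depending on $n$ and $p_0$ [D, T].
* **(F2)** On a ball compactly contained in its domain, an ∞-harmonic function is the uniform limit of the $p$-harmonic functions with its boundary values [BDM, J].
* **(F3)** Let $a(\xi)$ be smooth, uniformly elliptic, and constant for large $|\xi|$. On a ball, $\operatorname{tr}(a(Dw)D^2w)=0$ has a classical solution for any continuous boundary values. Classical solutions satisfy an interior $C^{1,\beta}$ estimate depending only on $a$, the ball and their $C^1$ norm [GT, Chapters 13 and 15].
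* **(F4)** Let $a(\xi)\ge0$ be smooth, and uniformly elliptic with bounded $C^2$ norm near $\xi=0$. There is $\delta>0$, depending only on these bounds and the dimension, such that solutions of $\operatorname{tr}(a(Dw)D^2w)=0$ with $|w|\le\delta$ in $B_1$ satisfy $\|w\|_{C^2(B_{1/2})}\le1$ [S2].
* **(F5)** A nonconstant planar $p$-harmonic function has $Du\in C\cap W^{1,2}_{\rm loc}$ and is smooth outside a discrete critical set [BI]. A nonconstant quasiregular map is a holomorphic function composed with a sense-preserving homeomorphism [AIM].

## 2. Fits and limits

Let $H$ be a real Hilbert space. Write $z=(x,t)\in H\times\mathbb R$, and let $\mathbb B_R$ be the closed ball of radius $R$ in $H\times\mathbb R$. No constant in Sections 2 and 3 depends on $H$.

For $v:H\times\mathbb R\to\mathbb R$ and $s>0$, put
$$T^sv(x,t)=\sup_y\Big[v(y,t+s)-\frac{|y-x|^2}{2s}\Big],\qquad T_sv(x,t)=\inf_y\Big[v(y,t-s)+\frac{|y-x|^2}{2s}\Big],$$
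and $T^0v=T_0v=v$. The *slope* of the chord from $(x,t)$ to $(y,t+s)$ is
$$\frac1s\Big(v(y,t+s)-v(x,t)-\frac{|y-x|^2}{2s}\Big).$$
The suprema of the slopes of chords of duration $s$ that start, respectively end, at $z$ are
$$S^+(z,s)=\frac{T^sv(z)-v(z)}s,\qquad S^-(z,s)=\frac{v(z)-T_sv(z)}s .$$

For $(q,e)\in H\times\mathbb R$ let $\ell_{q,e}(h,s)=q\cdot h+(e-|q|^2/2)s$. We call $(q,e)$ a **$K$-fit** at $(x,t)$ on scale $\tau$ if
$$|v(x+h,t+s)-v(x,t)-\ell_{q,e}(h,s)|\le K\tau+\frac{|h-sq|^2}{\tau}\qquad(h\in H,\ |s|\le\tau).\tag{2.1}$$
A *fit* is a $1$-fit. The function $v$ is *normalized* if $v(0)=0$ and $(0,0)$ is a fit at $0$ on scale $1$.

A fit defines a normalized function, its **frame**:
$$\tilde v(h,s)=\frac{v(x+\tau h+\tau sq,\ t+\tau s)-v(x,t)}\tau-q\cdot h-\Big(e+\frac{|q|^2}2\Big)s .$$
Expanding squares shows that passing to the frame divides scales by $\tau$, subtracts $e$ from all slopes, and subtracts $(q,e)$ from all $K$-fits.

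**Lemma 2.1.** *Let $R\ge1$. Let $v$ be normalized and have fits at all points of $\mathbb B_R$ on all scales $\tau\le R+1$. Put $\lambda(r)=1+|\log r|$.*

(a) *These fits satisfy $|q|+|e|\le C\lambda(\tau)$ at $0$, and $|v(z)|\le C|z|\lambda(|z|)^2$ on $\mathbb B_{R+1}$.*

(b) *They satisfy $|q|+|e|\le C_R\lambda(\tau)$ at all points of $\mathbb B_R$, and $|v(z)-v(z')|\le C_R|z-z'|^{7/8}$ on $\mathbb B_R$.*

(c) *If $R\ge\max(T,4/\delta)$, then $|v(x,t)|\le C_{\delta,T}+\delta|x|^2$ for all $x\in H$ and $|t|\le T$.*

*Proof.* Consider a fit at $0$ on a scale in $[1/2,2]$. Testing (2.1) with $s=0$, $|h|=1$ bounds $q$. Testing with $h=0$, $s=1/2$ then bounds $e$. Iterating in successive frames gives the first part of (a). The fit on scale $|z|$ gives the second.

Since $v$ is bounded on $\mathbb B_{R+1}$, the same tests bound the fits on scale $1$ at points of $\mathbb B_R$. Then (b) follows as (a) did. For (c), use the fit at $0$ on scale $\max(T,4/\delta)$. ∎

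To pass to limits we use ultraproducts. Fix a free ultrafilter on $\mathbb N$. Write $\lim$ for limits along it, and say "for most $i$" for a set of indices belonging to it. The ultraproduct of Hilbert spaces $H_i$ consists of bounded sequences $(x_i)$, modulo those with $\lim|x_i|=0$. It is a Hilbert space with inner product $\lim x_i\cdot y_i$.

**Lemma 2.2.** *Let $v_i:H_i\times\mathbb R\to\mathbb R$ be normalized. Suppose that for every $R$ and all large $i$, the function $v_i$ has fits at all points of $\mathbb B_R$ on all scales up to $R$. On the ultraproduct define $v([x_i],t)=\lim v_i(x_i,t)$. Then:*

(a) *$v$ is normalized and has fits at every point and scale.*

(b) *If $(x_i,t_i)$ is bounded, then $T^sv([x_i],\lim t_i)=\lim T^sv_i(x_i,t_i)$, and likewise for $T_s$.*

(c) *If $v$ is affine, there are bounded $(q_i,e_i)$ such that, for every $\delta>0$ and most $i$,*
$$|v_i-\ell_{q_i,e_i}|\le\delta(1+|x|^2)\qquad\text{for }|t|\le1 .$$
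*In particular, for every $K>0$, most $v_i$ have a $K$-fit at $0$ on scale $1$.*

*Proof.* By Lemma 2.1(b), $v$ is well defined, and fits at bounded points on a fixed scale are bounded. Their limits are fits, which proves (a).

By Lemma 2.1(c), the extrema in (b) can be restricted to a ball whose radius is independent of $i$. Representing a competitor by a sequence gives one inequality. Taking almost optimal points for each $i$ gives the other.

In (c), $v$ is continuous, so $v=\ell_{q,e}$ with $q=[q_i]$. Put $e_i=e$. Then $\lim\sup_{\mathbb B_R}|v_i-\ell_{q_i,e_i}|=0$ for each $R$, as one sees by choosing almost maximizing points. Lemma 2.1(c) controls large $|x|$. ∎

## 3. A Liouville theorem in Hilbert space

Let $\mathcal Z$ be the class of functions $v:H\times\mathbb R\to\mathbb R$ such that

* $v$ has a fit at every point and scale;
* for every $z$, the function $s\mapsto T^sv(z)$ is convex and $s\mapsto T_sv(z)$ is concave on $[0,\infty)$.

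This class is invariant under translations, frames, the reflection $v\mapsto-v(x,-t)$, and the limits of Lemma 2.2. For $v\in\mathcal Z$, the slopes $S^\pm(z,s)$ are nondecreasing in $s$. If $v$ is also normalized, Lemma 2.1(c) therefore gives
$$S^\pm((x,t),s)\le C_\delta+\delta|x|^2\qquad(|t|\le3,\ s\le1,\ \delta>0).\tag{3.1}$$
Moreover $S^\pm(0,1)\ge-1$. Passing to frames, we see that every fit $(q,e)$ at $z$ on scale $\tau$ satisfies
$$|S^\pm(z,\tau)-e|\le C.\tag{3.2}$$

**Theorem 3.1.** *Every $v\in\mathcal Z$ is affine.*

We begin with a version of the rigidity argument of Crandall and Evans [CE].

**Lemma 3.2.** *If $v\in\mathcal Z$ and $S^+(z,\cdot)$ and $S^-(z,\cdot)$ are both constant for some $z$, then $v$ is affine.*

*Proof.* We may assume $z=0$ and $v(0)=0$. Call the two constants $a$ and $b$.

Fix $(x,t)$. By Lemma 2.1(a), $|v(z')|=O(|z'|^{9/8})$ at infinity. So for large $s$, only points with $|y|\le s^{5/4}$ matter in the supremum defining $T^sv(x,t)$. For these,
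$$v(y,t+s)-\frac{|y-x|^2}{2s}\le a(t+s)+\frac{|y|^2}{2(t+s)}-\frac{|y-x|^2}{2s}\le as+O(s^{1/2}).$$
By monotonicity of $S^+$, every chord has slope at most $a$. By reflection, every chord has slope at most $b$. Hence $a=b$. After subtracting $at$, all slopes are nonpositive.

For $s\ne0$ put $\epsilon(q,s)=\big|v(sq,s)-s|q|^2/2\big|$. By hypothesis $\inf_q\epsilon(q,s)=0$. For $s,s'>0$, the chord from $(-s'q',-s')$ to $(sq,s)$ gives
$$\frac{ss'}{2(s+s')}|q-q'|^2\le\epsilon(q,s)+\epsilon(q',-s').$$
So all minimizing sequences, for all $s$, converge to one vector $q$. Thus $v(sq,s)=s|q|^2/2$ for all real $s$. Apply the slope bound to the chords joining $(x,t)$ and $(sq,s)$, and let $s\to\pm\infty$. This gives $v(x,t)=q\cdot x-t|q|^2/2$. ∎

### Proof of Theorem 3.1

**Step 1: the envelope.** Let $X$ range over $H$-valued random variables with finitely many values, and write $\operatorname{Var}X=\mathbb E|X-\mathbb EX|^2$. Define
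$$D=\sup_{X,\ t\in\mathbb R,\ \tau>0}\ \frac1\tau\Big[\mathbb Ev(X,t)-v(\mathbb EX,t)-\frac{\operatorname{Var}X}{2\tau}\Big].$$
The fit at $(\mathbb EX,t)$ on scale $2\tau$ shows that $0\le D\le2$. In Steps 1–3 we assume $D>0$ and derive a contradiction.

For $t>0$ put
$$W(x,t)=\sup_{\mathbb EX=x}\Big[\mathbb Ev(X,t)-\frac{\operatorname{Var}X}{2t}\Big]-Dt,\qquad d=v-W .$$
Then $0\le d\le Dt$. By choosing the origin of time, we can make $d(x,t)/t$ as small as we like at some point. Both $D$ and $d/t$ are unchanged if we pass to a frame at $(x,t)$ on scale $t$ and place its centre at $(0,1)$. We then say that $v$ is *normalized at $(0,1)$*.

*Claim A. For $t_0>0$, the function $s\mapsto T^sW(a,t_0)$ is convex on $[0,\infty)$.*

Put
$$\Phi(X,t)=\frac{\operatorname{Var}X}{2t}+\frac{|\mathbb EX-a|^2}{2(t-t_0)},$$
where for $t=t_0$ the last term means the constraint $\mathbb EX=a$. We must show that $f(t)=\sup_X[\mathbb Ev(X,t)-\Phi(X,t)]$ is convex on $[t_0,\infty)$.

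Given $t_0\le t_1<t_2$ and $X_2$, define $X_1$ by
$$X_1-\mathbb EX_1=\frac{t_1}{t_2}(X_2-\mathbb EX_2),\qquad\mathbb EX_1-a=\frac{t_1-t_0}{t_2-t_0}(\mathbb EX_2-a).$$
By Cauchy–Schwarz, for $t>t_1$ and all $Y$,
$$\Phi(Y,t)\le\Phi(X_1,t_1)+\frac{\mathbb E|Y-X_1|^2}{2(t-t_1)},$$
with equality at $(X_2,t_2)$. Hence the convex function
$$t\mapsto\mathbb E\,T^{t-t_1}v(X_1,t_1)-\Phi(X_1,t_1)$$
lies below $f$ on $[t_1,\infty)$, and at $t_2$ it is at least $\mathbb Ev(X_2,t_2)-\Phi(X_2,t_2)$. Taking the supremum over $X_2$ gives the convexity inequality for $f$ at $t_1<t_2<t_3$, for any $t_3$.

*Claim B. If $v$ is normalized at $(0,1)$, then $W(0,1+s)\ge W(0,1)-Cs$ for $0<s\le1$.*

Let $t=1+s$. The function $W(\cdot,t)+Dt-|\cdot|^2/2t$ is the concave envelope of $v(\cdot,t)-|\cdot|^2/2t$. It is locally bounded, so it has a supergradient $-y/t$ at $0$. This gives
$$T^tv(y,0)+\frac{|y|^2}{2t}\le W(0,t)+Dt .$$
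In particular $v(y,t)+|y|^2/4\le C$, so $|y|\le C$ by Lemma 2.1(c). By convexity,
$$T^tv(y,0)\ge T^1v(y,0)+s\,(v(y,1)-v(y,0))\ge T^1v(y,0)-Cs.$$
Finally, the definition of $W$ gives $W(0,1)+D\le T^1v(y,0)+|y|^2/2$. These three inequalities prove the claim.

**Step 2: propagation of near contact.** We prove the following statement, with an absolute constant $A\geq2$ that we take to be a power of $2$.

> **(P)** Let $\delta\le1/8$ be a power of $2$. Suppose $d(x,t)\le\delta t$, and let $(q,e)$ be a fit at $(x,t)$ on scale $t$. Let $t'\in[4\delta t,2t]$, with $t'/t$ a power of $2$. Then there is $x'$ such that
> $$|x'-x-(t'-t)q|\le At,\qquad d(x',t')\le A\delta t,\qquad S^-((x',t'),t')\ge e-A.$$

We may assume that $v$ is normalized at $(0,1)$, with $(q,e)=0$ and $d(0,1)\le\delta$. The letters $x,t$ are now free again. For $0\le t\le3$ set
$$\kappa=\delta/20,\qquad\mu=1-\kappa t,\qquad(\hat x,\hat t)=(x,t)/\mu .$$
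Then $0\le\hat t-t\le\delta/2$. For two points with $t<t'$, expanding squares gives
$$\frac{|x'-x|^2}{2(t'-t)}+\frac{\kappa|x'|^2}{2\mu'}-\frac{\kappa|x|^2}{2\mu}=\frac{|\hat x'-\hat x|^2}{2(\hat t'-\hat t)}.\tag{3.3}$$
Define
$$c(y,t_1;x,t)=\frac{|y-\hat x|^2}{2(t_1-\hat t)}+\frac{\kappa|x|^2}{2\mu},\qquad V(x,t)=\sup_y\big[W(y,t+2\delta)-c(y,t+\delta;x,t)\big].$$
By (3.3), for $s\ge0$ and $t+s\le3$,
$$\begin{aligned}T^sV(x,t)&=\sup_y\big[W(y,t+s+2\delta)-c(y,t+s+\delta;x,t)\big]\\&=T^{\,t+s+\delta-\hat t}\,W(\hat x,\hat t+\delta)-\frac{\kappa|x|^2}{2\mu}.\end{aligned}$$
By Claim A, this is convex in $s$.

For $0\le t\le2$ let
$$g(t)=\sup_{x,y}\big[W(y,t+4\delta)-v(x,t)-c(y,t+3\delta;x,t)\big].\tag{3.4}$$
Equivalently, $g(t)=\sup_{x,y}[V(y,t+2\delta)-v(x,t)-|y-x|^2/4\delta]$. Therefore
$$g(t)=\sup_H(T^{2\delta}V-v)(\cdot,t)=\sup_H(T^\delta V-T_\delta v)(\cdot,t+\delta)=\sup_H(V-T_{2\delta}v)(\cdot,t+2\delta).$$
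Convexity of $T^sV$ and concavity of $T_sv$ give
$$2(T^\delta V-T_\delta v)\le(T^{2\delta}V-v)+(V-T_{2\delta}v).$$
Taking suprema at time $t+\delta$, we obtain
$$2g(t)\le g(t+\delta)+g(t-\delta)\qquad(\delta\le t\le2-\delta).\tag{3.5}$$

Next we bound $g$. Since $|y-\hat x|^2\ge\frac78|y-x|^2-7(\kappa t/\mu)^2|x|^2$, for $t\le2$ we have
$$c(y,t+3\delta;x,t)\ge\frac{|y-x|^2}{8\delta}+\frac{|y-x|^2}{48\delta}+\frac{\delta|x|^2}{100}.$$
Let $\sigma$ be the slope, for $v$, of the chord from $(x,t)$ to $(y,t+4\delta)$. Then the bracket in (3.4) is at most
$$-d(y,t+4\delta)+4\delta\sigma-\frac{|y-x|^2}{48\delta}-\frac{\delta|x|^2}{100}.\tag{3.6}$$
By (3.1), $\sigma\le C+|x|^2/800$. Hence $g\le C\delta$ on $[0,2]$. Taking $x=y=0$ and using Claim B gives $g(1)\ge-C\delta$. By (3.5), it follows that $g\ge-C\delta$ on all of $\delta\mathbb Z\cap[0,2]$.

Now let $t'$ be the time in (P), take $t=t'-4\delta$, and choose $x,y$ that attain (3.4) up to an error $\delta$. Then (3.6) is at least $-C\delta$. Together with the upper bound for $\sigma$, this yields
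$$|x|\le C,\qquad|y-x|\le C\delta,\qquad d(y,t')\le C\delta,\qquad\sigma\ge-C.$$
Since $S^-((y,t'),t')\ge S^-((y,t'),4\delta)\ge\sigma$, statement (P) holds with $x'=y$.

**Step 3: the contradiction.** Fix $m\in\mathbb N$, and put $J=2m^2$ and $t_j=2^{j-J}$. Choose the origin of time and a frame so that $v$ is normalized at $(0,1)$ and $d(0,1)\le t_0A^{-J-1}/8$.

Applying (P) once gives a point $z_0=(x_0,t_0)$ with
$$|x_0|\le A,\qquad d(z_0)\le A^{-J}t_0/8,\qquad S^-(z_0,t_0)\ge-A.$$
By (3.2), $S^+(z_0,t_0)\ge-C$. By (3.1), $S^\pm(z_0,1)\le C$. So the nondecreasing sequence $(S^++S^-)(z_0,t_j)$, $0\le j\le J$, increases by at most $C$ in total. Hence there is $k\in[m,J-m]$ such that
$$S^\pm(z_0,t_{k+m})-S^\pm(z_0,t_{k-m})\le C/m.\tag{3.7}$$

Starting from $z_0$, apply (P) repeatedly, doubling the time at each step. We obtain points $z_j=(x_j,t_j)$, with fits $(q_j,e_j)$ on scale $t_j$, such that
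$$d(z_j)\le A^{j-J}t_j/8,\qquad|x_{j+1}-x_j-t_jq_j|\le At_j.$$
Lemma 2.1(b), in the frame at $z_j$, gives $|q_{j+1}-q_j|\le C$. Therefore
$$|x_k-x_0-(t_k-t_0)q_k|\le C\sum_{j<k}(k-j)t_j\le Ct_k .$$

Let $v_m$ be the frame at $z_k$. In this frame $z_0$ lies in $\mathbb B_C$. Also
$$\sup_{\mathbb EX=0}\Big[\mathbb Ev_m(X,0)-\tfrac12\mathbb E|X|^2\Big]=D-\frac{d(z_k)}{t_k}\ge D-A^{-m}.\tag{3.8}$$
By (3.7) and Lemma 2.2, the limit of the $v_m$ belongs to $\mathcal Z$ and has constant slopes $S^\pm$ at one point. By Lemma 3.2 it is affine. By Lemma 2.2(c), the left side of (3.8) tends to $0$ along the ultrafilter. This contradicts $D>0$.

**Step 4: conclusion.** Thus $D=0$. Letting $\tau\to\infty$ in the definition of $D$ shows that $v$ is concave in $x$. By reflection it is also convex in $x$. So $v=a(t)+b(t)\cdot x$, and
$$T^sv(x,t)=a(t+s)+b(t+s)\cdot x+\tfrac s2|b(t+s)|^2 .$$
This is convex in $s$ for every $x$, which forces $b$ to be affine. Since $v$ grows subquadratically, $b$ is constant. Then $a$ is convex. Using $T_s$ shows that $a$ is also concave. ∎

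## 4. Two viscosity lemmas

In this section $H=\mathbb R^n$. Put $F[v]=D^2v[(D_xv,1)]$. For $\nu\ge0$, the equation $F[v]+\nu\Delta_xv=0$ is invariant under frames.

**Lemma 4.1.** (a) *Let $\theta\ge0$. If $\Delta_\infty u+\theta|Du|^2\Delta u\ge-M$, then $v(x,t)=u(x)$ satisfies $F[v]+\theta|D_xv|^2\Delta_xv\ge-M$.*

(b) *Let $F[v]\ge-M$ in an open set $O$. Suppose that $s\mapsto T^sv(z)$ is continuous on $[0,s_0]$, and that for $0<s<s_0$ the supremum is attained in $O$. Then $T^sv(z)+Ms^2/2$ is convex on $[0,s_0]$.*

*The reflected statements hold for supersolutions.*

*Proof.* (a) Let $\psi$ touch $v$ from above, say at $0$. There $\psi_t=0$ and $\psi_{tt}\ge0$. For $\epsilon>0$ put $b=D_x\psi_t(0)/(\psi_{tt}(0)+\epsilon)$. The function
$$\varphi(x)=\psi(x,-b\cdot x)+\epsilon(b\cdot x)^2/2$$
touches $u$ from above at $0$. At that point $D\varphi=D_x\psi$ and $D^2\varphi[\xi]=\min_r\{D^2\psi[(\xi,r)]+\epsilon r^2\}$. Thus $\Delta_\infty\varphi\le F[\psi]+\epsilon$ and $\Delta\varphi\le\Delta_x\psi$. Let $\epsilon\to0$.

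(b) Take $z=0$. If $g$ touches $T^sv(0)$ from above at some $s$, then $\psi(y,t)=g(t)+|y|^2/2t$ touches $v$ from above at a maximizer. The last term of $\psi$ is linear along $(D_y\psi,1)$. Hence $g''(s)=F[\psi]\ge-M$. ∎

The next lemma uses the method of Ishii and Lions [IL].

**Lemma 4.2.** *Let $\sigma(P)$, $P\in\mathbb R^N$, be an $N\times m$ matrix. Suppose that for $|P|,|P'|\ge1$:*

* *$\|\sigma(P)\|\le\Lambda|P|$ and $\|\sigma(P)-\sigma(P')\|\le\Lambda|P-P'|$, in the Hilbert–Schmidt norm;*
* *for some unit vector $f$, the vector $\sigma(P)f$ is parallel to $P$ and has length at least $1/(\Lambda|P|)$.*

*Let $w$ solve $\operatorname{tr}(\sigma\sigma^T(Dw)D^2w)=0$ in $B_1$, for test functions whose gradient has length at least $1$. Suppose $|w(x)-w(y)|\le C_0|x-y|^{7/8}$ on $\overline B_1$. Then $w$ is $L(\Lambda,C_0)$-Lipschitz on $B_{1/2}$.*

*Proof.* Fix $x_0\in B_{1/2}$. Let $\omega(r)=r-r^{3/2}/3$ and
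$$\Psi(x,y)=L\omega(|x-y|)+32C_0|x-x_0|^2.$$
It suffices to show that $w(x)-w(y)\le\Psi(x,y)$ when $L$ is large.

Suppose that $w(x)-w(y)-\Psi(x,y)$ has a positive maximum at $(x,y)$. With $r=|x-y|$, positivity gives
$$L\le2C_0r^{-1/8},\qquad|x-x_0|^2\le r^{7/8}/32.$$
So for large $L$, the distance $r$ is small and both points are interior. Put $P=D_x\Psi$ and $P'=-D_y\Psi$. Then $P'$ is parallel to $x-y$, $L/4\le|P'|\le L$, and $|P-P'|\le Cr^{7/16}$.

Choose an orthonormal basis $(f_k)$ of $\mathbb R^m$ in which $f_1$ is the vector supplied for $P'$. Put $\xi_k=\sigma(P)f_k$ for all $k$. Put $\zeta_1=-\sigma(P')f_1$, and $\zeta_k=\sigma(P')f_k$ for $k>1$. The theorem of sums and the equation give
$$0\le\sum_kD^2\Psi[(\xi_k,\zeta_k)].$$

The component of $\xi_1-\zeta_1$ along $x-y$ has length at least $2/(\Lambda L)-Cr^{7/16}\ge1/(\Lambda L)$. For every $k$, the component of $\xi_k-\zeta_k$ orthogonal to $x-y$ is $O(r^{7/16})$. Since $\omega''=-r^{-1/2}/4$, we get
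$$0\le-cL^{-1}r^{-1/2}+CLr^{-1/8}+CL^2\le-cr^{-3/8}+Cr^{-1/4}.$$
This is false for small $r$. ∎

**Corollary 4.3.** *For all $p\in[2,\infty)$, a $p$-harmonic function in $B_1\subset\mathbb R^n$ satisfies $|Du|\le C(n)\operatorname{osc}_{B_1}u$ in $B_{3/4}$.*

*Proof.* For $p\le8n$ use (F1). For $p>8n$, comparison with $|x-y|^{(p-n)/(p-1)}$ on punctured balls gives a uniform interior $C^{7/8}$ bound. Apply Lemma 4.2 on small balls, with $\sigma(P)=\big[\,P/|P|,\ (p-2)^{-1/2}I\,\big]$. ∎

**Corollary 4.4.** *Let $0\le\nu<\infty$. If $v$ solves $F[v]+\nu\Delta_xv=0$ in $\mathbb R^n\times\mathbb R$ and has fits at every point and scale, then $v$ is affine.*

*Proof.* If $\nu=0$, then $v\in\mathcal Z$ by Lemmas 2.1 and 4.1(b), and Theorem 3.1 applies.

Let $\nu>0$. Let $\sigma(P)$ be the square matrix with columns $(P_x,1)$ and $\sqrt\nu\,(e_k,0)$, $1\le k\le n$. Its inverse has norm at most $C(1+|P|)$, so Lemma 4.2 applies. Let $(q_R,e_R)$ be a fit at $0$ on scale $R$. By Lemma 2.1(b) and Lemma 4.2, its frame is $L$-Lipschitz on $\mathbb B_{1/2}$, with $L$ independent of $R$. Thus
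$$|D_xv-q_R|\le L,\qquad\big|v_t+q_R\cdot D_xv-e_R-|q_R|^2/2\big|\le L$$
almost everywhere on $\{|t|\le R/4,\ |x-tq_R|\le R/4\}$. Comparing with $R=1$ near the origin shows that $q_R$ and $e_R$ are bounded. Hence $v$ is globally Lipschitz.

We may therefore modify $\sigma\sigma^T$ for large $|P|$ so that (F3) applies. On any ball, let $h$ be the classical solution with the boundary values of $v$. Then $v-h$ satisfies uniformly elliptic extremal inequalities with locally bounded drift, and the strong maximum principle gives $v=h$. Now apply the estimate in (F3) to $(v(Rz)-v(0))/R$ and let $R\to\infty$. It shows that $Dv$ is constant. ∎

## 5. Proofs of Theorem 1, Corollary 2 and Theorem 3

Let $u:\mathbb R^n\to\mathbb R$ be $1$-Lipschitz, and regard it as a function of $(x,t)$. Let $K_u(x,\tau)$ be the infimum of those $K$ for which $u$ has a $K$-fit at $(x,0)$ on scale $\tau$. The choice $(q,e)=0$ shows that $K_u\le1/4$. Put $\rho(x)=1-|x|$.

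**Proposition 5.1.** *The estimate*
$$K_u(x,\tau)\le C\,(\tau/\rho(x))^\gamma\qquad(x\in B_1,\ \tau>0)$$
*holds in each of the following cases.*

(A) *$|\Delta_\infty u|\le1$ in $B_2$. Here $\gamma>0$ and $C$ are absolute.*

(B) *$u$ is $p$-harmonic in $B_2$ and $p\ge p_0$. Here $\gamma>0$, $C$ and $p_0$ depend only on $n$.*

*Proof.* Suppose the estimate fails with $\gamma=1/i$ and $C=i$ for functions $u_i$. In case (A) their dimensions are arbitrary. In case (B) the dimension is fixed and $p_i\to\infty$.

**Rescaling.** For sufficiently small $\eta_i>0$, the supremum of
$$K_{u_i}(x,\tau)\Big(\frac{\rho(x)}{\tau+\eta_i}\Big)^{1/i}$$
is finite and exceeds $i$. Choose $(x_i,\tau_i)$ at which at least half of the supremum is attained, and put $\epsilon_i^2=4K_{u_i}(x_i,\tau_i)$. Then
$$\tau_i/\rho(x_i)\to0,\qquad\tau_i^{1/i}\le\epsilon_i^2\le1,\tag{5.1}$$
and
$$K_{u_i}(x,\tau)\le\frac{\epsilon_i^2}2\Big(\frac{R\rho(x_i)}{\rho(x)}\Big)^{1/i}\qquad(R\ge1,\ \tau\le R\tau_i).\tag{5.2}$$

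Let $U_i(x)=u_i(x_i+\epsilon_i\tau_ix)/(\epsilon_i^2\tau_i)$. A $K$-fit for $u_i$ on scale $\tau$ corresponds to a $(K/\epsilon_i^2)$-fit for $U_i$ on scale $\tau/\tau_i$. Choose a fit $(q_i,e_i)$ for $U_i$ at $0$ on scale $1$. Since $U_i$ is $\epsilon_i^{-1}$-Lipschitz, $\epsilon_i|q_i|\le3$. The frame is
$$v_i(x,t)=U_i(x+tq_i)-U_i(0)-q_i\cdot x-(e_i+|q_i|^2/2)t .$$

Points of $\mathbb B_R$ correspond to original points within distance $4R\tau_i$ of $x_i$. By (5.1) and (5.2), Lemma 2.2 applies to the $v_i$. By the choice of $\epsilon_i$, no $v_i$ has a $\frac15$-fit at $0$ on scale $1$. So Lemma 2.2(c) gives a contradiction once we show that the limit $v$ is affine.

**Case (A).** On the rescaled domain, $|\Delta_\infty U_i|\le M_i:=\tau_i/\epsilon_i^2$, and $M_i\to0$ by (5.1). For $z\in\mathbb B_R$ and $s\le R$, the extrema defining $T^sv_i(z)$ and $T_sv_i(z)$ are attained at points corresponding to $\overline B_{5R\tau_i}(x_i)$. This ball lies in $B_2$ for large $i$.

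By Lemma 4.1, $T^sv_i(z)+M_is^2/2$ is convex and $T_sv_i(z)-M_is^2/2$ is concave on $[0,R]$. Hence $v\in\mathcal Z$, and $v$ is affine by Theorem 3.1.

**Case (B).** Pass to a subsequence along which $v_i\to v$ locally uniformly and $\nu_i:=|q_i|^2/p_i\to\nu\in[0,\infty]$. By Lemma 4.1(a),
$$F[v_i]+\frac{|q_i+D_xv_i|^2}{p_i-2}\,\Delta_xv_i=0$$
on any given bounded set, for large $i$. If $\nu<\infty$, then $F[v]+\nu\Delta_xv=0$, and $v$ is affine by Corollary 4.4.

It remains to treat $\nu_i\to\infty$. We drop the index $i$ from the notation. Put $T=\nu^{5/2}$ and $K=T^{1/i}$. By (5.2), $U$ has $K$-fits at $0$ on all scales in $[1,T]$. Let $(Q,E)$ be one on scale $T$. Compare $K$-fits on consecutive dyadic scales using $s=0$ and $|h|$ equal to $\sqrt K$ times the scale. This gives
$$|Q-q|\le C\sqrt K\log T=o(\sqrt\nu).$$
In particular $|Q|^2/p=(1+o(1))\nu$.

Rotate so that $Q=|Q|e_n$, write $x=(x',x_n)$, and define $b$ by $b|Q|=E+|Q|^2/2$. Taking $h=0$ and $s=\sqrt K\,T/|Q|$ in (2.1) gives $\big|b-|Q|\big|\le2\sqrt K$. Taking $h=x$ and $s=x_n/|Q|$ gives
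$$|U(x)-U(0)-bx_n|\le KT+|x'|^2/T\qquad(|x_n|\le T|Q|).$$
Let $l=\nu^2|Q|$, and define on $B_1$
$$w(y)=\frac p{bl}\Big(U\big(ly'/\sqrt p,\ ly_n\big)-U(0)-bly_n\Big).$$
Since $bl/p=(1+o(1))\nu^3$, we have $|w|\le CK\nu^{-1/2}\to0$.

In the original variables, the region used has diameter at most $C\tau\nu^2\le C\tau^{1-2/i}\to0$. So $U$ is $p$-harmonic there. Consequently
$$\Big(1-\frac2p\Big)D^2w\Big[\Big(D'w,\,1+\frac{w_n}p\Big)\Big]+\Big(\frac{|D'w|^2}p+\Big(1+\frac{w_n}p\Big)^2\Big)\Big(\Delta'w+\frac{w_{nn}}p\Big)=0 .$$
This equation satisfies the hypotheses of (F4) uniformly for large $p$. Hence, on the image of $B_{1/2}$,
$$|D^2U[\xi]|\le C\nu^{-2}\big(|\xi'|^2+\xi_n^2/p\big).$$
For each $R$ and large $i$, this image contains all points $x+tq$ with $(x,t)\in\mathbb B_R$. We have $D^2v_i[(h,s)]=D^2U[h+sq]$, with $|q'|^2\le\nu$ and $q_n^2/p\le\nu$. So $|D^2v_i|\le C/\nu\to0$ on $\mathbb B_R$, and $v$ is affine. ∎

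**From fits to Hölder gradients.** In either case of the proposition, put $\alpha=\gamma/(2+\gamma)$. For $|x|\le1/2$ and $r>0$, use (2.1) with $s=0$ and $\tau=r^{2/(2+\gamma)}$. We obtain vectors $q_r$ with
$$|u(x+h)-u(x)-q_r\cdot h|\le Cr^{1+\alpha}\qquad(|h|\le r).$$
Thus $|q_r-q_{r/2}|\le Cr^\alpha$. So $Du(x)$ exists, and $|u(x+h)-u(x)-Du(x)\cdot h|\le C|h|^{1+\alpha}$. Comparing the expansions at $x$ and $y$ on the ball $B_{|x-y|}(x)$ gives
$$|Du(x)-Du(y)|\le C|x-y|^\alpha\qquad(x,y\in B_{1/2}).\tag{5.3}$$
This step introduces no dependence on the dimension.

**Proof of Theorem 1.** By homogeneity assume $\operatorname{osc}u\le1$ and $M\le1$. For $y\in B_{3/4}$ let $\varphi(x)=10|x-y|-|x-y|^2$. Then $\varphi>1$ on $\partial B_{1/8}(y)$, and $\Delta_\infty\varphi<-1$ in the punctured ball. So $\pm(u-u(y))-\varphi$ has no positive maximum, and $u$ is $10$-Lipschitz in $B_{3/4}$.

For $x_0\in B_{1/2}$, extend $x\mapsto u(x_0+x/10)$ from $B_2$ to a $1$-Lipschitz function on $\mathbb R^n$, and apply (5.3). This bounds the Hölder quotient for nearby pairs of points. The Lipschitz bound handles the other pairs. ∎

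**Proof of Theorem 3.** For $p\le p_0(n)$ use (F1). For $p\ge p_0(n)$, argue as for Theorem 1, using Corollary 4.3 and case (B). The last assertion follows from the Arzelà–Ascoli theorem. ∎

**Proof of Corollary 2.** Work in a ball $B_{3R}$ compactly contained in the domain, on which $|D\ln p|\le\Lambda$. Define $\varphi$ by $\varphi(0)=0$ and $\varphi'(r)=\exp(Le^{-(\Lambda+1)r})$. Take $L$ so large that $\varphi(R)>\operatorname{osc}_{B_{3R}}u$.

For $y\in B_{2R}$, the operator in (1.1), applied to $\varphi(|x-y|)$, is at most $-(\varphi')^3\ln\varphi'<0$. As above, $|u(x)-u(y)|\le\varphi(|x-y|)$ on $B_R(y)$, so $u$ is locally Lipschitz. Test functions therefore have locally bounded gradients at contact points. Thus (1.1) gives $|\Delta_\infty u|\le M$ locally, and Theorem 1 applies. ∎

## 6. The plane: proof of Theorem 4

Identify $\mathbb R^2$ with $\mathbb C$, and let $2\le p<\infty$. Let $m\in[2,4)$ be the positive root of
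$$m(m-1)+(p-1)(m-4)=0.\tag{6.1}$$
Then $\beta:=m-1$ equals $1/\alpha_p$. For $c\in\mathbb C$ put $G_c(P)=|P|^{m-2}\operatorname{Re}(\bar cP^2)$. Its gradient is
$$Z_c(P)=\Big(\frac m2+1\Big)c\,|P|^{m-2}\bar P+\Big(\frac m2-1\Big)\bar c\,|P|^{m-4}P^3 .$$
This map is locally Lipschitz in $P$ and real-linear in $c$, and $|Z_c(P)|\le4|c||P|^\beta$.

Let $a(P)=I+(p-2)P\otimes P/|P|^2$. Away from critical points, the $p$-Laplace equation reads $\operatorname{tr}(a(Du)D^2u)=0$. In polar coordinates, (6.1) says that $G=G_c$ satisfies
$$\operatorname{tr}\big(a^{-1}D^2G\big)=\frac{G_{rr}}{p-1}+\frac{G_r}r+\frac{G_{\theta\theta}}{r^2}=0.\tag{6.2}$$

**Lemma 6.1.** *Let $u$ be $p$-harmonic in $B_1$ with $|Du|\le1$, and let $|c|\le1/20$. Then $Y(x)=x-Z_c(Du(x))$ is injective on $B_{1/2}$.*

*Proof.* We may assume that $u$ is nonconstant. By (F5), $Y\in C\cap W^{1,2}_{\rm loc}$. Almost everywhere $DY=I-BA$, where $A=D^2u$ and $B=D^2G_c(Du)$.

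Write $a=a(Du)$. The symmetric matrices $A'=a^{1/2}Aa^{1/2}$ and $B'=a^{-1/2}Ba^{-1/2}$ are trace-free, by the equation and by (6.2). The product of two symmetric trace-free $2\times2$ matrices acts as multiplication by a complex number. The same is therefore true of
$$a^{-1/2}\,DY\,a^{1/2}=I-B'A'.$$
Hence $\|DY\|^2\le(p-1)\det DY$ in the operator norm, and $Y$ is quasiregular.

We also have $|Y(x)-x|\le1/5$. So $Y$ is nonconstant, and on $B_{0.95}$ it has degree one over every point of $Y(B_{1/2})\subset B_{0.7}$. By (F5), the degree counts preimages with positive multiplicities. Each such point therefore has exactly one preimage. ∎

**Lemma 6.2.** *For all $c,P,P'\in\mathbb C$,*
$$|Z_c(P)-Z_c(P')|\ge\tfrac1{24}\,|c|\,|P-P'|^\beta.$$

*Proof.* By homogeneity assume $|c|=1$ and $|P'|\le|P|=1$. Put $R=|P'|^\beta$. Let $2\phi$ be the angle between $P$ and $P'$, and let $s=\sin\phi$. Define $d_1,d_3\ge0$ by
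$$d_1^2=(1-R)^2+4Rs^2,\qquad d_3^2=(1-R)^2+4R\sin^23\phi .$$
These are the lengths of the increments of $|P|^{m-2}\bar P$ and $|P|^{m-4}P^3$.

Using $\sin3\phi=s(3-4s^2)$, and then Cauchy–Schwarz with $(1-R)^2+4R\le4$, we find
$$9d_1^2-d_3^2\ge8\big[(1-R)^2+4Rs^4\big]\ge2d_1^4 .$$
Hence $3d_1-d_3\ge d_1^3/3$. Put $\lambda=m/2-1\in[0,1)$, so that $\beta=1+2\lambda$. The triangle inequality and the weighted AM–GM inequality give
$$|Z_c(P)-Z_c(P')|\ge(\lambda+2)d_1-\lambda d_3\ge2(1-\lambda)d_1+\frac\lambda3d_1^3\ge\frac13d_1^{\,\beta}.$$
Finally, $|P-P'|\le d_1+(|P'|-R)\le2d_1$ and $\beta\le3$. ∎

**Proof of Theorem 4.** First let $p<\infty$ and $|Du|\le1$ in $B_1$. Take $x,y\in B_{1/2}$ with $P=Du(x)\ne P'=Du(y)$. By Lemma 6.2, the real-linear map $c\mapsto Z_c(P)-Z_c(P')$ is invertible. Choose $c$ such that
$$Z_c(P)-Z_c(P')=x-y.$$
For this $c$ we have $Y(x)=Y(y)$, so $|c|>1/20$ by Lemma 6.1. Lemma 6.2 now gives $|x-y|\ge|P-P'|^\beta/480$. By homogeneity, every $p$-harmonic function in $B_1$ satisfies
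$$|Du(x)-Du(y)|\le\|Du\|_{L^\infty(B_1)}\,\big(480\,|x-y|\big)^{\alpha_p}\qquad(x,y\in B_{1/2}).$$

Apply this on balls of radius $1/4$ centred in $B_{1/2}$, and use Corollary 4.3. This proves the theorem for finite $p$, with an absolute constant. For $p=\infty$, approximate by (F2) on slightly smaller balls and pass to the limit, using $\alpha_p\to1/3$. ∎
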